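\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\db{\bar\partial}
\newcommand\cA{\mathcal{A}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Topological vector bundles without holomorphic structure]{Topological vector bundles without holomorphic structure over Hermitian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Chern classes of holomorphic vector bundles satisfy polynomial relations which fail for topological bundles of the same rank. As a consequence, every Hermitian symmetric space of compact type carries topological vector bundles with no holomorphic structure, with the possible exception of projective spaces, odd-dimensional quadrics, their products with $\C P^1$, and $(\C P^1)^3$. Over a Grassmannian other than a projective space, and over $\C P^a\times\C P^b$ with $a,b\ge2$, such bundles exist in every rank from $2$ to the dimension minus $2$. Over products of projective spaces of large dimension we determine all the relations. Explicit examples are given in complex dimension four, the lowest possible.
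\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

Once the topological complex vector bundles over a projective manifold $M$ are known, the next step towards a holomorphic classification is to decide which of them carry a holomorphic structure. The Chern classes of such a bundle must be algebraic. When $M$ is rational homogeneous this condition is empty, and the question is whether every topological bundle is holomorphic. Let $n$ denote the complex dimension of $M$.

For $n=2$, Schwarzenberger \cite{Sch} showed that algebraicity of the Chern classes is sufficient.

For $n=3$, Atiyah and Rees \cite{AR} used a construction of Horrocks to give every rank $2$ bundle over $\C P^3$ a holomorphic structure. B\u{a}nic\u{a} and Putinar \cite{BP} then proved that algebraicity of the Chern classes is sufficient over every projective threefold.

For $n=4$, the topological bundles of rank $3$ and $4$ are classified by Yang \cite{Ya}. Much less is known about holomorphic structures when $n\ge4$. Asok, Fasel and Hopkins \cite{AFH1} found a motivic obstruction to \emph{algebraic} structures over affine fourfolds. No motivic obstruction is expected over cellular varieties \cite{AFH2}, and a comparison theorem to this effect is announced in \cite{ABH}. Over $\C P^n$, bundles without holomorphic structure would follow from a conjecture of Grauert and Schneider on unstable bundles; see \cite[\S1.3]{BV}.

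The closest earlier work is that of Ramadoss \cite{R1}. Using the big Chern classes of Kapranov \cite{Ka}, he proved that, over suitable Grassmannians, the higher Adams operations of the universal quotient bundle are not classes of vector bundles. Combined with the unstable Adams operations of Sullivan \cite{Su}, his theorem already gives topological bundles without holomorphic structure over those Grassmannians, of the same rank as the universal bundle.

We shall obtain an obstruction which reaches all ranks up to $n-2$ and applies to a much larger class of manifolds, including products of projective spaces.

Throughout, $M$ is a connected compact K\"ahler manifold of dimension $n$ with K\"ahler form $\omega$. We put
\[
V_r(M)=H^{1,1}(M)\times\dots\times H^{r,r}(M)
\]
and write its elements as $c=1+c_1+\dots+c_r$. The total Chern class $c(E)$ of a holomorphic bundle of rank at most $r$ is a point of $V_r(M)$. A form is called parallel if it is parallel for the Levi-Civita connection.

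\begin{theorem}
\label{thm:main}
Suppose that $\omega$ represents an integral class $h$, and that for some $a\ge2$ a nonzero parallel primitive $(a,a)$-form represents an integral class $u$. Let $a\le r\le n-a$ and $b=r+2-a$.

\smallskip\noindent
$(A)$ There is a polynomial function $\Phi$ on $V_r(M)$ such that
\begin{itemize}
\item[(1)] $\Phi(c(E))=0$ for every holomorphic vector bundle $E$ of rank $r$;
\item[(2)] $\Phi(1+su+th^b)$ is a nonzero polynomial in $s$ and $t$.
\end{itemize}

\smallskip\noindent
$(B)$ There are infinitely many pairwise non-isomorphic topological vector bundles of rank $r$ over $M$, with total Chern class of the form $1+su+th^b$, which have no holomorphic structure.
\end{theorem}

Over a product of projective spaces, $h_i$ denotes the hyperplane class of the $i$-th factor.

\begin{theorem}
\label{thm:prod}
$(C)$ Let $a,b\ge2$ and let $s,t$ be nonzero integers. No holomorphic vector bundle of rank at most $a+b-2$ over $\C P^a\times\C P^b$ has total Chern class
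\[
1+s\,h_1^a+t\,h_2^b .
\]
If $s$ and $t$ are sufficiently divisible, this is the total Chern class of a topological bundle of rank $\max(a,b)$.

\smallskip\noindent
$(D)$ Let $E$ be a holomorphic vector bundle of rank $r$ over $M=\C P^{n_1}\times\dots\times\C P^{n_k}$, where $n_i\ge2r$ for all $i$. Then
\[
c(E)=(1+\ell_1)\cdots(1+\ell_r)\quad\text{for some }\ell_1,\dots,\ell_r\in H^2(M;\C).
\]
\end{theorem}

\begin{remark}
Neither theorem assumes stability. By $(C)$, there are bundles of rank $m$ over $\C P^m\times\C P^m$ which acquire no holomorphic structure even after $m-2$ trivial line bundles are added. Statement $(D)$ accounts for all polynomial relations among the Chern classes, because sums of line bundles give a Zariski dense subset of the set of such products.
\end{remark}

Theorem \ref{thm:main} applies, for instance, to any polarized abelian variety with a nonzero primitive Hodge class of degree $2a\ge4$. Its main application is the following, in which $b_i$ denotes the $i$-th Betti number.

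\begin{corollary}
\label{cor:hss}
Let $M$ be a Hermitian symmetric space of compact type. Suppose that $b_{2a}(M)>b_{2a-2}(M)$ for some $a\ge2$. Then $2a\le n$, and for every $r$ with $a\le r\le n-a$ the Chern classes of holomorphic bundles of rank $r$ have density zero among those of topological bundles of rank $r$.

Such an $a$ exists unless $M$ is a projective space, an odd-dimensional quadric, the product of one of these with $\C P^1$, or $(\C P^1)^3$. For all other Grassmannians and products of projective spaces one can take $a=2$.
\end{corollary}

Density is measured by counting points in large balls of $V_r(M)$.

\begin{remark}
For the spaces excluded in Corollary \ref{cor:hss} we have $H^{2i}(M;\C)=h^{i-1}H^2(M;\C)$ for all $i\ge1$. The map $(\ell_1,\dots,\ell_r)\mapsto\prod(1+\ell_j)\in V_r(M)$ is then a submersion at $(h,2h,\dots,rh)$, so sums of line bundles have Zariski dense Chern classes. The list of exceptions is therefore exact as far as polynomial relations are concerned. In particular, we do not settle the question for $\C P^n$ itself. Nor do we treat ranks $r\ge n-1$.
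\end{remark}

In dimension four the relations take a simple form. On the quadric $Q^4=\mathrm{Gr}(2,4)$, let $h$ be the hyperplane class and let $\pi_1,\pi_2$ be the classes of the two families of planes.

\begin{corollary}
\label{cor:four}
Let $E$ be a holomorphic vector bundle of rank $2$ over $M$.
\begin{itemize}
\item[$(i)$] If $M=\C P^2\times\C P^2$ and $c_1(E)^2-4c_2(E)=\delta_0h_1^2+\delta_1h_1h_2+\delta_2h_2^2$, then $\delta_1^2=4\delta_0\delta_2$.
\item[$(ii)$] If $M=Q^4$, $c_1(E)=dh$ and $c_2(E)=d_1\pi_1+d_2\pi_2$, then $d_1=d_2$ or $2(d_1+d_2)=d^2+1$.
\end{itemize}
There are topological bundles of rank $2$ with total Chern class $1+24h_1h_2$ over $\C P^2\times\C P^2$ and $1+24\pi_1$ over $Q^4$. They have no holomorphic structure.
\end{corollary}

A motivic vector bundle of rank $r$ is a map to $BGL_r$ in the $\mathbb A^1$-homotopy category. In \cite{AFH2} the algebraization problem is divided into two steps: lifting a topological bundle to a motivic one, and representing the motivic bundle by an algebraic one. The second step can fail over a projective cellular variety.

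\begin{corollary}
\label{cor:mot}
There is a motivic vector bundle of rank $2$ over $\C P^2\times\C P^2$ which is not represented by any algebraic vector bundle.
\end{corollary}

The relations come from the Cayley--Hamilton theorem, applied to one copy of the curvature matrix and traced against the square of a second copy. They are constructed in Section \ref{s:pre}. Sections \ref{s:main} and \ref{s:prod} contain the proofs of the two theorems, and Section \ref{s:cor} those of the corollaries.

\section{Preliminaries}
\label{s:pre}

Let $\Omega$ be the holomorphic cotangent bundle of $M$, and let $\cA$ be the graded commutative algebra of smooth sections of $\Lambda^*(\Omega\oplus\Omega\oplus\overline\Omega)$. In local holomorphic coordinates $x^1,\dots,x^n$, it is generated over the smooth functions by odd elements
\[
\xi^i,\quad \eta^i,\quad d\bar x^i,
\]
where $\xi^i$ and $\eta^i$ are the two copies of $dx^i$. The Dolbeault operator $\db$ is an odd derivation of $\cA$ which kills these generators. Its cohomology is $\bigoplus H^q(M,\Omega^i\otimes\Omega^j)$. We denote by $R(M)$ the part of even total degree, which is a commutative ring. Repeated coordinate indices are summed.

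By an \emph{odd field} we mean a $\db$-closed odd element of $\cA$ with values in the holomorphic tangent bundle. Locally it is $v=v^i\partial_i$, with $v^i$ odd and $\db v^i=0$. The substitution $dx^i\mapsto v^i$, $d\bar x^i\mapsto d\bar x^i$ defines an algebra homomorphism $\sigma_v$ from the differential forms on $M$ to $\cA$. It commutes with $\db$ and induces a ring homomorphism
\[
\sigma_v\colon\bigoplus_iH^{i,i}(M)\to R(M).
\]
For the odd fields $\xi=\xi^i\partial_i$ and $\eta=\eta^i\partial_i$ we write $\alpha'=\sigma_\xi\alpha$ and $\alpha''=\sigma_\eta\alpha$.

Let $D$ be the even derivation of $\cA$ which sends $\xi^i$ to $\eta^i$ and kills functions, $\eta^i$ and $d\bar x^i$. It commutes with $\db$, so it acts on $R(M)$. All these operations extend to forms with values in a holomorphic bundle.

Let $E$ be a holomorphic vector bundle with a Hermitian metric. Let $\Theta$ be the curvature of its Chern connection, and put $F=\frac{\sqrt{-1}}{2\pi}\Theta$. Then $c(E)$ is represented by $\det(1+F)$. For $c\in V_r(M)$ define $p(c)=\sum_{j\ge1}p_j$, with $p_j\in H^{j,j}(M)$, by
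\begin{equation}
\label{eq:newton}
\log c=\sum_{j\ge1}(-1)^{j-1}\frac{p_j}{j}.
\end{equation}
When $c=c(E)$, the class $p_j$ is represented by $\tr F^j$. Set
\[
A=F',\qquad B=F''=DA.
\]
Locally $A$ and $B$ are $\db$-closed matrices whose entries lie in the even part of $\cA$, a commutative ring.

The first lemma is the cohomological Bianchi identity for the Atiyah class, which we take from Kapranov \cite{Ka}. The second is a form of the theorem of Ramadoss \cite[Theorem 5]{R2} that the big Chern classes are determined by the Chern character. We give proofs in the present notation.

\begin{lemma}
\label{lem:bianchi}
For any odd fields $v,w$ there is an odd field $\{v,w\}$, independent of $E$, such that $[\sigma_vF,\sigma_wF]-\sigma_{\{v,w\}}F$ is $\db$-exact.
\end{lemma}

\begin{proof}
Let $\theta_i\,dx^i$ be the connection matrix in a local holomorphic frame. Then $\Theta=dx^i\wedge\Theta_i$, where $\Theta_i=-\db\theta_i$. Let $\Gamma^k_{ij}$ be the Christoffel symbols of $M$. The matrices of $(0,1)$-forms
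\[
\Theta_{ij}=\partial_i\Theta_j+[\theta_i,\Theta_j]-\Gamma^k_{ij}\Theta_k
\]
are the components of the covariant derivative of $\Theta$ in the holomorphic directions. Hence $v^iw^j\Theta_{ij}$ is globally defined. Since $\db\Theta_j=0$, we have
\[
\db\Theta_{ij}=-(\Theta_i\Theta_j+\Theta_j\Theta_i)-(\db\Gamma^k_{ij})\Theta_k .
\]
As $v^i$, $w^j$ and the entries of $\Theta_i$ are odd,
\[
[v^i\Theta_i,w^j\Theta_j]=-v^iw^j(\Theta_i\Theta_j+\Theta_j\Theta_i).
\]
It follows that
\[
\db(v^iw^j\Theta_{ij})=[\sigma_v\Theta,\sigma_w\Theta]-v^iw^j(\db\Gamma^k_{ij})\Theta_k .
\]
Up to sign, the $\db\Gamma^k_{ij}$ are the components of the curvature tensor of $M$. Thus
\[
\{v,w\}=\tfrac{\sqrt{-1}}{2\pi}\,v^iw^j(\db\Gamma^k_{ij})\,\partial_k
\]
is a globally defined odd field with the required property.
\end{proof}

\begin{lemma}
\label{lem:tau}
For every $j\ge0$ there is a linear map $\tau_j\colon\bigoplus_{i\ge1}H^{i,i}(M)\to R(M)$ such that
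\begin{itemize}
\item[(1)] $\tr(B^2A^j)$ represents $\tau_j(p(c(E)))$ for every holomorphic bundle $E$;
\item[(2)] $\tau_j$ vanishes on $H^{i,i}(M)$ for $i>j+2$;
\item[(3)] $\tau_j(\alpha)=\dfrac{D^2\alpha'}{(j+2)(j+1)}$ for $\alpha\in H^{j+2,j+2}(M)$.
\end{itemize}
\end{lemma}

\begin{proof}
The free associative algebra $\C\langle X,Y\rangle$ is the enveloping algebra of the free Lie algebra $\mathfrak f$ on $X,Y$. Let $S_j$ be the average of all words with $j$ letters $X$ and two letters $Y$. Then $Y^2X^j-S_j$ is a linear combination of products of at most $j+1$ elements of $\mathfrak f$, without constant term. By the Poincar\'e--Birkhoff--Witt theorem these products can be taken symmetrized. By polarization we obtain an identity
\begin{equation}
\label{eq:pbw}
Y^2X^j=S_j+\sum_\nu e_\nu f_\nu^{\,i_\nu},\qquad e_\nu\in\C,\quad f_\nu\in\mathfrak f,\quad 1\le i_\nu\le j+1 .
\end{equation}

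Substitute the classes of $A$ and $B$ for $X$ and $Y$, working in the $\db$-cohomology of $\cA$ with values in $\End E$. By repeated use of Lemma \ref{lem:bianchi}, $f_\nu(A,B)$ is cohomologous to $\sigma_{v_\nu}F$ for an odd field $v_\nu$ which does not depend on $E$. Moreover,
\[
S_j(A,B)=\frac{D^2(A^{j+2})}{(j+2)(j+1)} .
\]
Taking traces in \eqref{eq:pbw}, we see that $\tr(B^2A^j)$ represents
\[
\frac{D^2p_{j+2}'}{(j+2)(j+1)}+\sum_\nu e_\nu\,\sigma_{v_\nu}(p_{i_\nu}).
\]
This expression is linear in $p$, and we take it as the definition of $\tau_j$.
\end{proof}

Fix such maps $\tau_j$, and define a polynomial map $\Psi_r\colon V_r(M)\to R(M)$ by
\begin{equation}
\label{eq:psi}
\Psi_r(c)=\sum_{i=0}^r(-1)^i\,c_i'\;\tau_{r-i}(p(c)),\qquad c_0=1 .
\end{equation}

\begin{lemma}
\label{lem:ch}
If $E$ is a holomorphic vector bundle of rank at most $r$, then $\Psi_r(c(E))=0$.
\end{lemma}

\begin{proof}
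After adding a trivial bundle we may assume that the rank is $r$. Let $\gamma_i$ be the $i$-th Chern form of $E$. The entries of $A$ commute, so the Cayley--Hamilton theorem gives
\[
\sum_{i=0}^r(-1)^i\gamma_i'A^{r-i}=0 .
\]
Multiply by $B^2$, take the trace, and apply Lemma \ref{lem:tau} (1).
\end{proof}

Nonzero elements of $R(M)$ will be detected as follows.

\begin{lemma}
\label{lem:parallel}
A nonzero parallel element of $\cA$ is $\db$-closed and is not $\db$-exact.
\end{lemma}

\begin{proof}
Since $M$ is K\"ahler, the Levi-Civita connection $\nabla$ induces the Chern connection on $\Omega^i\otimes\Omega^j$. On forms with values in this bundle, both $\db$ and its adjoint are composites of $\nabla$ with bundle maps. A parallel element is therefore harmonic, and on a compact manifold an exact harmonic form is zero.
\end{proof}

In contrast with Lemma \ref{lem:ch}, the Chern classes $c_1,\dots,c_r$ of topological bundles of rank $r$ satisfy no polynomial relation. The next lemma is a standard consequence of rational homotopy theory; compare Benoist and Voisin \cite[\S2.1]{BV}.

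\begin{lemma}
\label{lem:top}
For every $r$ there is an integer $N>0$ with the following property. For any classes $u_i\in H^{2i}(M;\Z)$, $1\le i\le r$, some topological bundle of rank $r$ over $M$ has Chern classes $Nu_1,\dots,Nu_r$.
\end{lemma}

\begin{proof}
Let $K=\prod_{i=1}^rK(\Z,2i)$. The Chern classes define a rational equivalence $BU(r)\to K$ of simply connected spaces of finite type, which is bijective on $\pi_2$. Its Moore--Postnikov tower therefore consists of principal fibrations with fibres $K(G,j)$, where $G$ is finite abelian.

Let $[m]\colon K\to K$ be multiplication by $m$. For a prime $q$, the ring $H^*(K;\Z/q)$ is generated by Steenrod operations on the fundamental classes, so $[q]^*$ is zero on it in positive degrees. Using a composition series of $G$, we find that $[\,|G|\,]^*$ is zero on $H^{>0}(K;G)$. Hence, if $[m]$ lifts to one stage of the tower, then $[m]\circ[\,|G|\,]$ lifts to the next. After finitely many steps we obtain an $N$ such that $[N]$ lifts beyond the real dimension of $M$. The composite of any map $M\to K$ with $[N]$ then lifts to $BU(r)$.
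\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{s:main}

We have to show that $\Psi_r$ does not vanish identically. The maps $\tau_j$ involve the curvature of $M$, but one coefficient of $\Psi_r$ can be computed without it.

For forms or classes $u$ of type $(a,a)$ and $v$ of type $(b,b)$, where $a,b\ge2$, put
\begin{equation}
\label{eq:bracket}
\langle u,v\rangle=\frac{D^2(u'v')}{a+b-1}-\frac{u'\,D^2v'}{b-1}-\frac{v'\,D^2u'}{a-1}.
\end{equation}

\begin{lemma}
\label{lem:st}
Let $u\in H^{a,a}(M)$ and $v\in H^{b,b}(M)$ with $a,b\ge2$, and let $r=a+b-2$. The coefficient of $st$ in $\Psi_r(1+su+tv)$ is $(-1)^r\langle u,v\rangle$.
\end{lemma}

\begin{proof}
Let $p=p(1+su+tv)$. By \eqref{eq:newton}, modulo $s^2$ and $t^2$ we have
\begin{equation}
\label{eq:p}
p\equiv(-1)^{a-1}a\,su+(-1)^{b-1}b\,tv+(-1)^{a+b}(a+b)\,st\,uv .
\end{equation}
By \eqref{eq:psi},
\begin{equation}
\label{eq:three}
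\Psi_r(1+su+tv)=\tau_r(p)+(-1)^as\,u'\,\tau_{b-2}(p)+(-1)^bt\,v'\,\tau_{a-2}(p).
\end{equation}
Both formulas remain valid when $a=b$. The coefficient of $st$ is therefore
\[
(-1)^r\bigl((a+b)\,\tau_r(uv)-b\,u'\,\tau_{b-2}(v)-a\,v'\,\tau_{a-2}(u)\bigr).
\]
In each term $\tau_j$ is applied to a class of type $(j+2,j+2)$, so the result follows from Lemma \ref{lem:tau} (3).
\end{proof}

\begin{lemma}
\label{lem:point}
Let $\omega$ be the standard K\"ahler form on $\C^n$ and let $u$ be a nonzero constant primitive $(a,a)$-form, with $a\ge2$. If $2\le b\le n-2a+2$, then $\langle u,\omega^b\rangle\ne0$.
\end{lemma}

\begin{proof}
The complex primitive $(a,a)$-forms make up an irreducible representation of $U(n)$, and $u\mapsto\langle u,\omega^b\rangle$ is linear and equivariant. It suffices to prove the assertion for a single primitive form. We choose
\[
u=dx^1\cdots dx^a\,d\bar x^{a+1}\cdots d\bar x^{2a}.
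\]

Up to a nonzero constant, $\omega^b$ is the sum of the forms $v_I=dx^I\,d\bar x^I$ over all subsets $I\subset\{1,\dots,n\}$ with $b$ elements. The operator $D$ does not affect the $d\bar x^i$, so the terms $\langle u,v_I\rangle$ for different $I$ cannot cancel. Take
\[
I=\{1,2\}\cup\{2a+1,\dots,2a+b-2\},
\]
which is allowed because $2a+b-2\le n$. Then
\[
u'=\xi^1\xi^2\,\alpha,\qquad v_I'=\xi^1\xi^2\,\beta,
\]
where $\alpha$ and $\beta$ are even monomials in the $\xi^i$, $i\ge3$, and the $d\bar x^i$, with no common factor.

We have $u'v_I'=0$. In $u'D^2v_I'$ a term survives only if both factors $\xi^1,\xi^2$ of $v_I'$ are differentiated, and similarly for $v_I'D^2u'$. Thus
\[
u'D^2v_I'=v_I'D^2u'=2\,\xi^1\xi^2\eta^1\eta^2\,\alpha\beta ,
\]
and
\[
\langle u,v_I\rangle=-2\Bigl(\frac1{a-1}+\frac1{b-1}\Bigr)\xi^1\xi^2\eta^1\eta^2\,\alpha\beta\ne0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} $(A)$]
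The inequalities $a\le r\le n-a$ say that $2\le b\le n-2a+2$. Insert the parallel representative of $u$ and the form $\omega^b$ into \eqref{eq:bracket}. Since $D$ commutes with the connection, the result is a parallel element of $\cA$. It is nonzero by Lemma \ref{lem:point}. Lemma \ref{lem:parallel} now gives
\begin{equation}
\label{eq:nonzero}
\langle u,h^b\rangle\ne0\quad\text{in }R(M).
\end{equation}
Choose a linear form $\varphi$ on $R(M)$ which does not vanish on this class, and put $\Phi=\varphi\circ\Psi_r$. Property (1) follows from Lemma \ref{lem:ch} and property (2) from Lemma \ref{lem:st}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} $(B)$]
Let $N$ be as in Lemma \ref{lem:top}. Since $a,b\le r$, for every $(s,t)\in(N\Z)^2$ there is a topological bundle of rank $r$ with total Chern class $1+su+th^b$. Different pairs give non-isomorphic bundles, because $u$ and $h^b$ are linearly independent. The nonzero polynomial $\Phi(1+su+th^b)$ takes a nonzero value at infinitely many of these pairs. By $(A)$, the corresponding bundles have no holomorphic structure.
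\end{proof}

\section{Proof of Theorem \ref{thm:prod}}
\label{s:prod}

In this section $M=\C P^{n_1}\times\dots\times\C P^{n_k}$, with the product of the Fubini--Study metrics. Put $y_i=h_i'$ and $z_i=h_i''$. On polynomials in these classes, $D$ acts as $\sum_iz_i\,\partial/\partial y_i$.

\begin{lemma}
\label{lem:indep}
The monomials $\prod_iy_i^{\alpha_i}z_i^{\beta_i}$ with $\alpha_i+\beta_i\le n_i$ for all $i$ are linearly independent in $R(M)$.
\end{lemma}

\begin{proof}
They have parallel representatives, so by Lemma \ref{lem:parallel} we may work at one point. Up to a common nonzero factor, $y_i$ and $z_i$ are there $\sum_j\xi^jd\bar x^j$ and $\sum_j\eta^jd\bar x^j$, summed over the $n_i$ coordinates of the $i$-th factor. Each monomial in question is therefore nonzero. Different monomials have different multidegrees in the generators $\xi$ and $\eta$ of the various factors.
\end{proof}

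\begin{lemma}
\label{lem:lower}
The map $\tau_j$ vanishes on $H^{i,i}(M)$ for all $i\ne j+2$.
\end{lemma}

\begin{proof}
For a line bundle with first Chern class $\ell$, the form $\tr(B^2A^j)$ represents $(\ell'')^2(\ell')^j$, which equals $\tau_j(\ell^{j+2})$. Lemma \ref{lem:tau} then gives $\sum_{i=1}^{j+1}\tau_j(\ell^i)=0$. Replacing $\ell$ by its integer multiples, we get $\tau_j(\ell^i)=0$ for each $i\le j+1$. The classes $\ell^i$ span $H^{i,i}(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prod} $(C)$]
Let $u=h_1^a$, $v=h_2^b$ and $r=a+b-2$. Since $u^2=v^2=0$, the congruence \eqref{eq:p} is an equality. Substitute it into \eqref{eq:three}. By Lemma \ref{lem:lower}, the terms linear in $(s,t)$ vanish. The coefficient of $s^2$ is a polynomial in $y_1,z_1$ alone, and that of $t^2$ is a polynomial in $y_2,z_2$ alone. These polynomials have degree $a+b$, which exceeds the dimension of either factor, so they vanish too. Hence
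\[
\Psi_r(1+su+tv)=(-1)^r\,st\,\langle h_1^a,h_2^b\rangle .
\]
In $\langle h_1^a,h_2^b\rangle$ the monomial $y_1^{a-1}z_1\,y_2^{b-1}z_2$ has coefficient $2ab/(a+b-1)$. By Lemma \ref{lem:indep}, the right hand side is nonzero when $st\ne0$. The first assertion now follows from Lemma \ref{lem:ch}, and the second from Lemma \ref{lem:top}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prod} $(D)$]
We may assume $r\ge2$. Write $c_i(E)=c_i(h_1,\dots,h_k)$, where $c_i$ is a homogeneous polynomial of degree $i$, and define polynomials $p_j$ by \eqref{eq:newton}. By Lemmas \ref{lem:ch} and \ref{lem:lower}, for every $m\ge r$ we have
\begin{equation}
\label{eq:poly}
\sum_{i=0}^r(-1)^i\,c_i(y)\,\frac{D^2p_{m-i+2}(y)}{(m-i+2)(m-i+1)}=0
\end{equation}
in $R(M)$. The left hand side has degree $m+2$. For $r\le m\le2r-2$ this degree is at most every $n_i$, so by Lemma \ref{lem:indep} equation \eqref{eq:poly} is an identity of polynomials. From now on $y$ and $z$ are regarded as points of $\C^k$.

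On a small ball around a general point $y$ we can write
\[
P(T,y):=\sum_{i=0}^r(-1)^ic_i(y)\,T^{r-i}=\prod_{j=1}^e\bigl(T-\lambda_j(y)\bigr)^{\mu_j},
\]
where the $\mu_j$ are positive integers and the $\lambda_j$ are holomorphic functions with pairwise distinct values. Then $p_q=\sum_j\mu_j\lambda_j^q$, and so
\[
\frac{D^2p_{q+2}}{(q+2)(q+1)}=\sum_j\mu_j\Bigl(\lambda_j^q\,(D\lambda_j)^2+\frac{\lambda_j^{q+1}}{q+1}\,D^2\lambda_j\Bigr).
\]
Fix $y$ in the ball and $z\in\C^k$, and substitute this into \eqref{eq:poly}. The terms containing $(D\lambda_j)^2$ disappear because $P(\lambda_j,y)=0$. What remains is
\begin{equation}
\label{eq:G}
\sum_j\mu_j\,G(\lambda_j)\,D^2\lambda_j=0,
\end{equation}
where $G(T)$ is the primitive of $T^{m-r}P(T,y)$ vanishing at $0$. Equation \eqref{eq:G} also holds for $G=1$, since $\sum_j\mu_j\lambda_j=c_1$ is linear. By linearity, it holds for every polynomial $G$ of degree at most $2r-1$ whose derivative is divisible by $P(T,y)$.

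Given $j$, Hermite interpolation provides a polynomial $G$ of degree at most $r+e-1\le2r-1$ such that
\[
G\equiv\delta_{ij}\pmod{(T-\lambda_i)^{\mu_i+1}}\qquad(1\le i\le e).
\]
Its derivative is divisible by $P(T,y)$, and \eqref{eq:G} yields $D^2\lambda_j=0$. As $y$ and $z$ were arbitrary, the Hessian of $\lambda_j$ vanishes on the ball, so $\lambda_j$ is an affine function. The factorization of $P$ is then an identity of polynomials. Setting $y=0$ shows that each $\lambda_j$ is linear. Consequently
\[
c(E)=\prod_j\bigl(1+\lambda_j(h_1,\dots,h_k)\bigr)^{\mu_j}.\qedhere
\]
\end{proof}

\section{Proof of the corollaries}
\label{s:cor}

\begin{proof}[Proof of Corollary \ref{cor:hss}]
Give $M$ an invariant K\"ahler metric with integral K\"ahler class. All harmonic forms are parallel, and $H^{2i}(M;\C)=H^{i,i}(M)$. By the hard Lefschetz theorem, $b_{2a}>b_{2a-2}$ implies that $2a\le n$ and that there is a nonzero primitive integral class of degree $2a$. Theorem \ref{thm:main} $(A)$ therefore places the Chern classes of holomorphic bundles of rank $r$ on a hypersurface of $V_r(M)$. By Lemma \ref{lem:top}, those of topological bundles contain a sublattice of finite index in the integral lattice. This proves the density statement.

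It remains to find $a$. Every irreducible $M$ has $b_2=1$. Apart from projective spaces and odd-dimensional quadrics, the irreducible spaces are listed below, with the least $a$ for which $b_{2a}=2$.
\begin{center}
\begin{tabular}{l|c}
$M$ & $a$\\ \hline
$\mathrm{Gr}(k,m)$, $2\le k\le m-2$ & $2$\\
$Q^{2m}$, $m\ge2$ & $m$\\
$Sp(m)/U(m)$ and $SO(2m+2)/U(m+1)$, $m\ge3$ & $3$\\
the Cayley plane, of dimension $16$ & $4$\\
the Freudenthal variety, of dimension $27$ & $5$
\end{tabular}
\end{center}
Suppose that $M$ has $k\ge2$ irreducible factors, of which $l$ have dimension at least two. Then $b_2=k$ and $b_4\ge\binom k2+l$. So we can take $a=2$ unless $M=(\C P^1)^3$, or $M=\C P^1\times Y$ with $Y$ irreducible. In the last case
\[
b_{2a}(M)-b_{2a-2}(M)=b_{2a}(Y)-b_{2a-4}(Y),
\]
which is positive when $Y$ and $a$ are taken from the table.
\end{proof}

In rank two it is convenient to express the relation through the discriminant $\Delta(E)=c_1(E)^2-4c_2(E)$.

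\begin{lemma}
\label{lem:two}
There is a linear map $L\colon H^{2,2}(M)\to R(M)$ such that
\[
\langle\Delta(E),\Delta(E)\rangle=L(\Delta(E))
\]
for every holomorphic bundle $E$ of rank $2$. If $\ell$ is the first Chern class of a holomorphic line bundle, then $\langle\ell^2,\ell^2\rangle=L(\ell^2)=0$.
\end{lemma}

\begin{proof}
For any class $\Delta$ of type $(2,2)$ we have $D^2\Delta'=2\Delta''$, and hence
\begin{equation}
\label{eq:quad}
\langle\Delta,\Delta\rangle=\tfrac23\bigl((D\Delta')^2-4\Delta'\Delta''\bigr).
\end{equation}
Let $\Delta=\Delta(E)$, and let $A_0,B_0$ be the trace-free parts of $A,B$. Then $\Delta'$, $D\Delta'$ and $\Delta''$ are represented by $2\tr A_0^2$, $4\tr A_0B_0$ and $2\tr B_0^2$. For $2\times2$ matrices one has
\[
\tr\bigl([A,B]^2\bigr)=2\bigl((\tr A_0B_0)^2-\tr A_0^2\,\tr B_0^2\bigr).
\]
Thus $\langle\Delta,\Delta\rangle$ is represented by $\frac{16}3\tr([A,B]^2)$.

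Put $w=\{\xi,\eta\}$. By Lemma \ref{lem:bianchi}, $\tr([A,B]^2)$ represents $\sigma_wp_2$, while $\sigma_wp_1$ is represented by $\tr[A,B]=0$. Since $\Delta=2p_2-p_1^2$, we can take $L=\frac83\sigma_w$.

Finally, $\langle\ell^2,\ell^2\rangle=0$ by \eqref{eq:quad}. The class $\ell^2$ is the discriminant of the sum of the line bundle and a trivial line bundle, so $L(\ell^2)=0$ as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:four}]
On $\C P^2\times\C P^2$ the squares $\ell^2$ span $H^4$, so $L=0$. By \eqref{eq:quad},
\[
0=\langle\Delta(E),\Delta(E)\rangle=\tfrac23\,(\delta_1^2-4\delta_0\delta_2)\,(y_1z_2-y_2z_1)^2 .
\]
The last factor is nonzero by Lemma \ref{lem:indep}. This proves $(i)$.

On $Q^4$ we have $h^2=\pi_1+\pi_2$, and $u=\pi_1-\pi_2$ is primitive. Write
\[
\Delta(E)=\alpha h^2+\beta u,\qquad \alpha=d^2-2(d_1+d_2),\quad\beta=-2(d_1-d_2).
\]
If $\beta\ne0$, then Lemma \ref{lem:two} gives, after division by $\beta$,
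\begin{equation}
\label{eq:Q4}
2\alpha\,\langle u,h^2\rangle+\beta\,\langle u,u\rangle=L(u).
\end{equation}
The dual of the tautological subbundle and the universal quotient bundle both have $c_1=h$, and their second Chern classes are $\pi_1$ and $\pi_2$ in some order. Hence \eqref{eq:Q4} holds for $(\alpha,\beta)=(-1,\pm2)$. It follows that $\langle u,u\rangle=0$ and $L(u)=-2\langle u,h^2\rangle$. Equation \eqref{eq:Q4} becomes $(\alpha+1)\langle u,h^2\rangle=0$, and \eqref{eq:nonzero} gives $\alpha=-1$. This proves $(ii)$.

We now construct the topological bundles. Let $M$ be either fourfold, regarded as a spin$^c$ manifold with characteristic class $c_1(M)$, and let $\wp=c_1(M)^2-2c_2(M)$ be its first Pontrjagin class. Identify $H^8(M;\Z)$ with $\Z$. By \cite[Theorem 1.1 $(A)$]{Ya}, a class $1+u_2+u_4$ with $u_i\in H^{2i}(M;\Z)$ is the total Chern class of a rank $4$ bundle if $\mathrm{Sq}^2$ kills the reduction of $u_2$ modulo $2$ and
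\[
u_4\equiv\wp u_2-u_2^2\pmod3,\qquad
u_4\equiv\tfrac14\bigl(2u_2^2+(\wp-3c_1(M)^2)u_2\bigr)\pmod2 .
\]
For any $w\in H^4(M;\Z)$ these conditions hold with $u_2=12w$ and $u_4=-72w^2$, because $\wp-3c_1(M)^2$ is divisible by $2$.

Let $W$ be the resulting bundle. Then $W\oplus\overline W$ is quaternionic, with total Chern class $(1+12w-72w^2)^2=1+24w$. For dimension reasons its structure group reduces to $Sp(2)$. The Euler class of the reduced bundle is $c_4=0$, so the structure group reduces further to $Sp(1)=SU(2)$. Thus $1+24w$ is the total Chern class of a rank $2$ bundle. The choices $w=h_1h_2$ and $w=\pi_1$ violate $(i)$ and $(ii)$ respectively.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mot}]
We work in the pointed $\mathbb A^1$-homotopy category over $\C$; see \cite{MV}. Let $S=S^1\wedge\mathbb G_m^{\wedge2}$. Then $S\simeq\mathbb A^2\setminus0\simeq SL_2$ and $\Sigma S\simeq\mathbb P^2/\mathbb P^1$. The adjoint $\iota\colon\Sigma S\to BSL_2$ of the equivalence $S\simeq SL_2$ realizes to a generator of $\pi_4(BSU(2))$.

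The product $\Sigma S\times\Sigma S$ is the cofibre of the Whitehead map $\Sigma(S\wedge S)\to\Sigma S\vee\Sigma S$. The composite of this map with $(\iota,\iota)$ is an element
\[
[\iota,\iota]\in[S^3\wedge\mathbb G_m^{\wedge4},BSL_2]=[S^2\wedge\mathbb G_m^{\wedge4},\mathbb A^2\setminus0].
\]
By \cite[Theorem 5.2.1]{AFH3}, over $\C$ the space $\mathbb A^2\setminus0$ is rationally equivalent to the motivic Eilenberg--Mac Lane space $K(\Z(2),3)$. After tensoring with $\Q$, the group above is therefore a motivic cohomology group of $\C$ of weight $-2$, which is zero. So $N[\iota,\iota]=0$ for some $N>0$.

By naturality of the Whitehead map with respect to the degree $N$ map of the factor $S^1$ of $S$, we have $[N\iota,\iota]=N[\iota,\iota]=0$. Hence $(N\iota,\iota)$ extends over $\Sigma S\times\Sigma S$. Pulling the extension back to $\mathbb P^2\times\mathbb P^2$ gives a motivic bundle of rank $2$ whose complex realization has total Chern class $1\pm(Nh_1^2+h_2^2)$. By Theorem \ref{thm:prod} $(C)$, no algebraic bundle represents it.
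\end{proof}

\end{document}
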